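\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Orthogonal Range Reporting Two Dimensions at a Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the problem of storing $n$ points in a fixed dimension $d\ge4$, in $n\log^{O(1)}n$ space, so that the $k$ points in an axis-parallel query box can be listed quickly. We describe a pointer machine data structure with worst-case query time
$O(\log n\,(\log n/\log\log n)^{\lfloor d/2\rfloor-2}+k)$.
This improves the previous bound of $O(\log^{d-3}n\log\log n+k)$, and it matches the lower bound of Afshani, Arge, and Larsen for every $d\ge4$. On the word RAM, our query time is $O((\log n/\log\log n)^{\lfloor d/2\rfloor-1}+k)$, where the best previous exponent was $d-3$.
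\end{abstract}

\section{Introduction}

A basic task of a database is to retrieve the records whose attributes fall within given ranges: for instance, the network flows with a given range of addresses, start times, durations, and sizes. Viewing the records as points and the query as a box, we obtain \emph{orthogonal range reporting}, one of the oldest problems of computational geometry.

The standard solution with near-linear space is the range tree, which turns a query into logarithmically many queries in one fewer dimension. More than four decades of work have improved the low-dimensional base cases of this recursion, but each further dimension has continued to cost an almost logarithmic factor in query time. The known lower bounds grow by such a factor only at every second dimension. It has been open which of these two rates is the true one.

We show that the lower bounds are tight. Our main tool is a kD-tree with a new splitting rule, which turns a query into logarithmically many queries in \emph{two} fewer dimensions. We state the problems in Section~\ref{sec:problems}, compare our bounds with earlier ones in Section~\ref{sec:results}, and explain the method and its sources in Section~\ref{sec:tech}. Sections~\ref{sec:two} and~\ref{sec:report} contain the proofs.

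\subsection{Orthogonal Range Searching Problems}
\label{sec:problems}

The input is a static set $P$ of $n$ points in $d$ dimensions. A point $q$ \emph{dominates} a point $p$, written $p\le q$, if $p_i\le q_i$ for every $i$.

\begin{description}
\item[Range Reporting Problem.] Preprocess $P$ so that, given a box $[x_1,y_1]\times\cdots\times[x_d,y_d]$, we can list the $k$ points of $P$ inside it. The \emph{emptiness} version asks only whether $k=0$.
\item[Dominance Reporting Problem.] Preprocess $P$ so that, given a point $q$, we can list the $k$ points of $P$ that $q$ dominates.
\end{description}

We use the two customary models. In the \emph{pointer machine}, memory consists of records of constant size, and a query can reach a record only by following pointers from an entry record. Coordinates are real numbers, which we will only compare. In the \emph{word RAM}, coordinates are integers that fit in a word of $w\ge\log n$ bits, and the usual word operations, including multiplication, take constant time. Space is counted in records or in words. The dimension is a constant, on which hidden constant factors may depend, and logarithms are binary.

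\subsection{Our Results}
\label{sec:results}

For every $d\ge4$ we obtain the following bounds, using $n\log^{O(d^2)}n$ space. The query algorithms are deterministic and their time bounds hold in the worst case.

\begin{itemize}
\item \emph{Pointer machine.} Range reporting takes time
\[
O\bigl(\log n\,(\log n/\log\log n)^{\lfloor d/2\rfloor-2}+k\bigr),
\]
which is optimal among all structures of size $n\log^{O(1)}n$. In particular, the time is $O(\log n+k)$ in four and five dimensions. We also obtain the optimal tradeoff when more space is available.

\item \emph{Word RAM.} Range reporting takes time
\[
O\bigl((\log n/\log\log n)^{\lfloor d/2\rfloor-1}+k\bigr).
\]
This is new for all $d\ge5$, and it is optimal for $d=5$.
\end{itemize}

The same bounds, without the term $k$, hold for emptiness queries.

Range trees~\cite{Ben80} use $O(n\log^{d-1}n)$ space and answer queries in time $O(\log^d n+k)$, from which fractional cascading~\cite{CG86} removes one logarithm. In the pointer machine, Afshani, Arge, and Larsen obtained time $O(\log n(\log n/\log\log n)^{d-3}+k)$~\cite{AAL09}, and later lowered the exponent $d-3$ to $d-4+1/(d-2)$~\cite{AAL12}. The most recent improvement we know of is by Nekrich and Rahul~\cite{NR23}, who achieved $O(\log n\log\log n+k)$ in four dimensions and $O(\log^{d-3}n\log\log n+k)$ in general. On the word RAM, following work of Chan, Larsen, and P\u{a}tra\c{s}cu~\cite{CLP11}, Nekrich~\cite{Nek21} obtained $O((\log n/\log\log n)^{d-3}+k)$. All of these structures use $n\log^{O(d)}n$ space, which is less than ours.

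The first pointer machine lower bound on query time that grows with the dimension was proved in~\cite{AAL10}. It showed that time $O(\log n+k)$ is impossible in six dimensions with $n\log^{O(1)}n$ space, leaving dimensions four and five undecided. The bound was strengthened in~\cite{AAL12} to the expression that we match. For the word RAM, P\u{a}tra\c{s}cu~\cite{Pat11} proved that four-dimensional emptiness queries require time $\Omega(\log n/\log\log n)$, given $n\log^{O(1)}n$ words of $O(\log n)$ bits. Our result shows that the fifth dimension adds nothing to this time.

\subsection{Our Techniques and Other Applications}
\label{sec:tech}

Our starting point is the work of Eppstein and Muthukrishnan~\cite{EM01} on packet filters. Building on Overmars and Yap~\cite{OY91}, they refine a kD-tree~\cite{Ben75} until its cells contain no rectangle corners. Within a cell each rectangle is then a \emph{stripe}, and can be treated as an object of one fewer dimension. They also shorten queries, at a cost in space, by merging several levels of a tree into one.

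We apply these ideas to the orthants $\{x:x\ge p\}$ for $p\in P$, but refine until the cells avoid the \emph{edges} of the orthants. An orthant that meets a cell then spans it in at least two directions, so two coordinates can be dropped. With an ordinary kD-tree this would take too much space, because a single edge can cross polynomially many cells. However, a query with large output can afford to use a range tree, as in Chazelle's filtering search~\cite{Cha86}. We therefore refine only along the monotone surface that separates queries with small output from those with large output, and we always bisect an edge of the cell that passes through this surface. Under this rule every axis-parallel line meets only polylogarithmically many cells. The rule was suggested by the projection inequality of Engel, Mitsis, Pelekis, and Reiher~\cite{EMPR20}, which bounds the size of an antichain of integer points by the total size of its projections along the axes.

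The recursion ends with three-dimensional dominance queries along a path in a tree. We answer them together, by fractional cascading~\cite{CG86} between shallow cuttings~\cite{Mat92,Afs08}. Links between nested shallow cuttings were used earlier in~\cite{Nek21,NR23}. Here we pass a sample of each node's points to its children, so that a search can climb the path quickly.

The results carry over to problems that reduce to range reporting. For example, the maximum-weight point in a query box in dimension $d\ge3$ can be found in time $O(\log^{\lceil d/2\rceil}n)$, by treating weight as another coordinate and performing a binary search with emptiness queries.

\section{Removing Two Dimensions}
\label{sec:two}

In this section we reduce a dominance query to a small number of dominance queries with two fewer coordinates.

\subsection{Capped Queries}

We replace each coordinate of each input point by its rank in $\{1,\dots,n\}$, breaking ties arbitrarily. A query can be translated into ranks in time $O(\log n)$ by binary search, or in time $O(\log n/\log\log n)$ on the word RAM by fusion trees~\cite{FW93}. We assume $n\ge4$, and fix for the rest of the paper
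\[
L=\lceil\log(n+1)\rceil,\qquad \tau=L^{d+1}.
\]
A \emph{grid point} has all its coordinates in $\{0,\dots,2^L-1\}$. Each subproblem concerns a subset $S$ of the input, viewed in some number $m\le d+1$ of coordinates. In each coordinate the points of $S$ have distinct positive values. All subproblems use the same $L$ and $\tau$.

A \emph{capped query} to $S$ with a grid point $q$ lists the points of $S$ dominated by $q$, each once, except that it may \emph{quit} before finishing if there are more than $\tau$ of them. It has \emph{overhead} $Q$ if it takes time $O(Q)$, plus constant time for each point listed.

Sets of polylogarithmic size can be handled by tabulating all the answers.

\begin{lemma}\label{lem:table}
Let $M$ be a set of at most $\mu$ grid points in $m$ dimensions, where $1\le\mu\le L^{O(1)}$. Let $f(q)$ be a pointer that depends only on how each coordinate of $q$ compares with the same coordinate of the points of $M$. Using space $O(\mu^m)$, we can evaluate $f$ in time $O(\log L)$ on the pointer machine and $O(1)$ on the word RAM. In particular, dominance reporting in $M$ can be done with these overheads in space $O(\mu^{m+1})$.
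\end{lemma}

\begin{proof}
The coordinates of $M$ divide each axis into at most $2\mu+1$ classes, and we store the value of $f$ for each combination of classes. On the pointer machine we reach this value through $m$ nested levels of balanced search trees. On the word RAM we find each class with a fusion tree, in time $O(1+\log\mu/\log w)=O(1)$, and index into an array. For dominance reporting, we let $f(q)$ point to a list of the answer.
\end{proof}

\subsection{A kD-tree with Few Line Crossings}

Fix a nonempty set $S$ in $m\ge3$ dimensions. Call a grid point \emph{deep} if it dominates more than $\tau$ points of $S$. A point that dominates a deep point is itself deep.

A \emph{dyadic interval} is a set of the form $\{a2^j,\dots,(a+1)2^j-1\}\subseteq\{0,\dots,2^L-1\}$, with $a$ and $j$ nonnegative integers. A \emph{cell} is a product $C=C_1\times\cdots\times C_m$ of dyadic intervals. We write $l$ and $u$ for its lowest and highest grid points, and call $C$ \emph{mixed} if $u$ is deep and $l$ is not. Consider the corners
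\[
c^j=(u_1,\dots,u_j,l_{j+1},\dots,l_m),\qquad 0\le j\le m,
\]
which satisfy $l=c^0\le c^1\le\cdots\le c^m=u$. We define a binary tree of cells as follows:

\begin{itemize}
\item The root is the whole grid.
\item A cell that is not mixed is a leaf.
\item For a mixed cell, let $i$ be the unique index such that $c^i$ is deep and $c^{i-1}$ is not. We \emph{split the cell in direction $i$}, forming its two children by bisecting $C_i$.
\end{itemize}

The split is possible because $c^{i-1}\ne c^i$ implies $l_i<u_i$. Each side can be bisected at most $L$ times, so the tree has height at most $mL$. The tree may be large, and we will build only part of it.

\begin{lemma}\label{lem:line}
Any axis-parallel line of grid points meets $O(L^{m+1})$ cells of the tree, counting all levels.
\end{lemma}

\begin{proof}
Let the line $\ell$ have direction $i$. The cells that it meets form a subtree containing the root. A cell has two children in this subtree only if it is split in direction $i$. We claim that such a cell $C$ is determined by its $m$ side lengths.

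For $j\ne i$, the side $C_j$ is the unique dyadic interval of its length that contains the $j$th coordinate of $\ell$. These sides determine every coordinate of $c^{i-1}$ and $c^i$ except the $i$th. Hence they determine the line $\ell'$ through these two corners, which is parallel to $\ell$. The deep points of $\ell'$ form a suffix of it. Since $c^i$ is deep and $c^{i-1}$ is not, the first deep point of $\ell'$ has its $i$th coordinate in $C_i$. Thus $C_i$ too is determined by its length, which proves the claim.

Each side has $L+1$ possible lengths, and different nodes are different cells. So at most $(L+1)^m$ nodes of the subtree have two children, and the subtree has at most $(L+1)^m+1$ leaves. Each leaf has at most $mL$ proper ancestors.
\end{proof}

\subsection{Stripes}

Let $C$ be a cell with extreme corners $l$ and $u$. A query in $C$ can dominate a point $p\in S$ only if $p\le u$. We divide the points $p\le u$ into two types:
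\begin{itemize}
\item $p$ is a \emph{stripe} of $C$ if $p_i\le l_i$ for at least two indices $i$. Its orthant then spans $C$ in these directions.
\item $p$ \emph{crosses} $C$ otherwise.
\end{itemize}
Every point of $S$ crosses the root, because its coordinates are positive. A point that crosses a cell also crosses the parent, since passing to the parent can only decrease $l$ and increase $u$.

\begin{lemma}\label{lem:stripes}
For any integer $s\ge1$ there is a rooted tree $T$ of cells, with a set $S_{v,J}\subseteq S$ for each node $v$ and each pair $J$ of coordinates, such that:
\begin{enumerate}
\item[(a)] The root is the whole grid, each internal node is partitioned by its at most $2^s$ children, and the height is at most $\lceil mL/s\rceil$.
\item[(b)] The number of nodes plus the total size of the sets is $O(2^sL^{m+1}|S|)$.
\item[(c)] If $p\in S_{v,J}$ and $q\in v$, then $p_i\le q_i$ for both $i\in J$.
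\item[(d)] The sets on any root-to-leaf path are pairwise disjoint.
\item[(e)] For each leaf $z$, either all grid points of $z$ are deep, or there is a set $E_z\subseteq S$ of at most $\tau$ points, disjoint from the sets on the path to $z$, such that every point of $S$ dominated by some $q\in z$ lies in $E_z$ or in one of those sets.
\end{enumerate}
\end{lemma}

\begin{proof}
If $p$ crosses $C$, then $l_j<p_j\le u_j$ for all but at most one $j$, so one of the $m$ axis-parallel lines through $p$ meets $C$. By Lemma~\ref{lem:line}, the number of pairs $(p,C)$ in which $p$ crosses a cell $C$ of the binary tree is
\[
X=O(L^{m+1}|S|).
\]
We prune the binary tree by deleting the proper descendants of every cell that no point crosses. At most $X$ internal nodes remain, and hence at most $2X+1$ nodes.

The nodes of $T$ are the leaves of the pruned tree together with its nodes of depth divisible by $s$. The parent of a node in $T$ is its nearest proper ancestor among these. This gives (a).

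The sets at the root are empty. At any other node $v$ we store the points that cross the parent of $v$ in $T$ and are stripes of $v$. Such a point $p$ goes into $S_{v,J}$, where $J$ consists of the first two indices with $p_i\le l_i$, and $l$ is the lowest corner of $v$. This gives (c). Each of the $X$ crossing pairs causes its point to be stored at no more than $2^s$ children, which gives (b). On any root-to-leaf path, the nodes crossed by $p$ form a nonempty initial segment, and $p$ can be stored only at the first node after that segment. This gives (d).

For (e), if the lowest corner of $z$ is deep then all of $z$ is deep. Otherwise let $E_z$ be the set of points that cross $z$. Since $z$ is a leaf, either $E_z$ is empty or the highest corner of $z$ is not deep; in both cases $|E_z|\le\tau$. The points of $E_z$ cross every node of the path, so none of them is stored on it. Finally, suppose $p\le q\in z$ and $p\in S\setminus E_z$, and let $v$ be the first node of the path that $p$ does not cross. The highest corner of $v$ dominates $q$, and hence $p$. So $p$ is a stripe of $v$, and is stored there.
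\end{proof}

The following theorem collects what we need from this section.

\begin{theorem}\label{thm:step}
Suppose that capped queries in dimension $m-2$ can be answered with overhead $Q\ge1$, using space $\sigma$ per point. Let $1\le s\le L$. Then capped queries in dimension $m$ can be answered using space
\[
O(2^sL^{m+1})\cdot\bigl(\sigma+L^{O(d^2)}\bigr)
\]
per point, with overhead $O(L+QL/s)$ on the pointer machine. On the word RAM, for $s=\lceil\log L\rceil$, the overhead is $O(QL/\log L)$.
\end{theorem}

\begin{proof}
We build the tree of Lemma~\ref{lem:stripes}. Each nonempty $S_{v,J}$ is stored in an $(m-2)$-dimensional structure, with the coordinates in $J$ removed. Each $E_z$ is stored in a table of size $O(\tau^{m+1})=L^{O(d^2)}$, by Lemma~\ref{lem:table}.

Given $q$, we first find the path to the leaf $z$ that contains it. On the pointer machine we walk down the pruned binary tree in time $O(L)$. On the word RAM, each node of $T$ has at most $2L$ children. Lemma~\ref{lem:table}, applied to their extreme corners, selects the right child in constant time, using $O(L^m)$ space per node. In both models the space bound now follows from (b).

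If all of $z$ is deep, we quit. Otherwise we query $E_z$ and the $O(L/s)$ sets on the path. By (c), a point of $S_{v,J}$ is dominated by $q$ if and only if it is dominated in the coordinates outside $J$. Hence, if one of these queries quits, then $q$ is deep and we may quit as well. If none quits, then by (d) and (e) each dominated point is listed exactly once.
\end{proof}

\section{Fast Range Reporting Queries}
\label{sec:report}

Applying Theorem~\ref{thm:step} down to three dimensions would cost a separate search in every three-dimensional set, which is too slow to match the lower bound. We stop instead at five dimensions, and search all the three-dimensional sets on a path together.

\subsection{Shallow Cuttings and Samples}

We use the shallow cutting lemma for three-dimensional dominance, in the following form.

\begin{lemma}[Afshani~\cite{Afs08}; see also~\cite{AT18}]\label{lem:cutting}
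There is an integer constant $c\ge1$ with the following property. For every finite set $M$ of three-dimensional points with distinct coordinates, and every integer $t\ge1$, there is a set $A$ of $O(1+|M|/t)$ points such that each point of $A$ dominates at most $ct$ points of $M$, and every point that dominates at most $t$ points of $M$ is dominated by a point of $A$.
\end{lemma}

We call $A$ a \emph{$t$-cutting} of $M$. We need its covering property only for grid points. So we may assume that $A$ consists of grid points, by replacing each of its points by the highest grid point that it dominates, and discarding it if there is none. For empty $M$ we take $A$ to consist of the highest corner of the grid.

\begin{lemma}\label{lem:sample}
Every set $M$ of three-dimensional grid points has a subset $R(M)$ of size at most $|M|/(4L)$ with the following property. Any grid point that dominates at most $c^2\tau$ points of $R(M)$ dominates at most $16c^2L\tau$ points of $M$.
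\end{lemma}

\begin{proof}
If $|M|\le16c^2L\tau$ we take the empty set. Otherwise we choose a uniformly random subset of size $\lfloor|M|/(4L)\rfloor\ge|M|/(8L)$. Consider a grid point that dominates more than $16c^2L\tau$ points of $M$. The number of sampled points that it dominates has mean $\mu>2c^2\tau$. By the Chernoff bound, which holds for sampling without replacement~\cite{Hoe63}, this number is at most $\mu/2$ with probability at most $e^{-\mu/8}\le e^{-\tau/4}$. There are $8^L$ grid points, and $\tau\ge L^5\ge16L$. So the sample fails with probability at most $8^Le^{-\tau/4}<1$.
\end{proof}

\subsection{Dominance Queries Along a Path}

\begin{lemma}\label{lem:path}
Let $T$ be a rooted tree of height $O(L/\log L)$ in which each node has at most $2L$ children. Let each node $v$ hold a set $S_v$ of input points, all viewed in the same three coordinates, such that the sets on each root-to-leaf path are disjoint. There is a structure of size $O(L\tau^4(|T|+\sum_v|S_v|))$ that, given a pointer to a leaf $z$, answers a capped query to the union of the sets on the path to $z$. The overhead is $O(L)$ on the pointer machine and $O(L/\log L)$ on the word RAM.
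\end{lemma}

\begin{proof}
Below each leaf we attach a chain of $\lceil L/\log L\rceil$ nodes with empty sets. We define augmented sets from the top down. At the root, $M_v=S_v$. At a node $v$ with parent $u$,
\[
M_v=S_v\cup R(M_u).
\]
Thus $M_v$ contains only points held by $v$ and its ancestors. At an original leaf $|M_v|\le n<2^L$, and each step down the chain divides the size by at least $4L$, so the augmented set at the bottom of the chain is empty. Each node passes at most a $1/(4L)$ fraction of its augmented set to each of at most $2L$ children. Hence $\sum|M_v|\le\sum|S_v|+\frac12\sum|M_v|$, that is, $\sum|M_v|\le2\sum|S_v|$.

Let $A_v$ be a $(c\tau)$-cutting of $M_v$. These cuttings have $O(L|T|+\sum|S_v|)$ points in total. Each $a\in A_v$ dominates at most $c^2\tau$ points of $M_v$. We store with $a$ a table, of size $O(\tau^4)$, for dominance reporting among the points of $S_v$ that it dominates.

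If $v$ has a parent $u$, we also give $a$ a list of \emph{links} into $A_u$. Let $D$ be the set of points of $M_u$ dominated by $a$. Since $R(M_u)\subseteq M_v$, Lemma~\ref{lem:sample} gives $|D|\le16c^2L\tau$. A $\tau$-cutting $B$ of $D$ therefore has $O(L)$ points. For $b\in B$, let $a\wedge b$ be the coordinatewise minimum of $a$ and $b$. A point of $M_u$ dominated by $a\wedge b$ belongs to $D$ and is dominated by $b$, so there are at most $c\tau$ such points. Some point of $A_u$ therefore dominates $a\wedge b$, and we link $a$ to one such point.

The links have the following property:
\begin{quote}
If a grid point $q\le a$ dominates at most $\tau$ points of $M_u$, then some link of $a$ leads to a point that dominates $q$.
\end{quote}
Indeed, such a $q$ dominates at most $\tau$ points of $D$, so $q\le b$ for some $b\in B$, and then $q\le a\wedge b$. By Lemma~\ref{lem:table}, a table of size $O(L^3)$ finds a link that dominates a given query, or determines that there is none. This completes the structure, and the space bound follows.

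A query starts at the bottom of the chain below $z$ and climbs to the root. At each node $v$ it holds a point $a\in A_v$ with $q\le a$; initially $a$ is the highest corner of the grid. Every point of $S_v$ dominated by $q$ is dominated by $a$, so the reporting table of $a$ lists them all. The query then follows a link that dominates $q$. If there is no such link, then $q$ dominates more than $\tau$ points of $M_u$. All of these are held on the path, so the query may quit. We visit $O(L/\log L)$ nodes and consult at most two tables at each, so Lemma~\ref{lem:table} gives the stated overheads.
\end{proof}

\begin{lemma}\label{lem:five}
Capped queries in five dimensions can be answered using space $L^{O(d^2)}$ per point, with overhead $O(L)$ on the pointer machine and $O(L/\log L)$ on the word RAM.
\end{lemma}

\begin{proof}
We use the tree of Lemma~\ref{lem:stripes} with $m=5$ and $s=\lceil\log L\rceil$. By (a) and (d), for each of the ten pairs $J$, the sets $S_{v,J}$ with the coordinates in $J$ removed satisfy the hypotheses of Lemma~\ref{lem:path}. We build these ten path structures. The rest of the structure and of the query is as in the proof of Theorem~\ref{thm:step}, except that ten path queries replace the separate queries to the sets $S_{v,J}$. By (c), a path query can quit only if $q$ is deep. The space bound follows from (b).
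\end{proof}

\subsection{The Range Reporting Algorithm}

It remains to assemble the recursion, pass from dominance queries to boxes, and handle the queries that quit.

\begin{theorem}\label{thm:main}
Let $d\ge4$ and $r=\lfloor d/2\rfloor-2$. For any integer $s$ with $1\le s\le L$, there is a pointer machine structure for range reporting with size $n2^{rs}\log^{O(d^2)}n$ and query time
\[
O\bigl(\log n\,(\log n/s)^r+k\bigr).
\]
There is also a word RAM structure with size $n\log^{O(d^2)}n$ and query time
\[
O\bigl((\log n/\log\log n)^{r+1}+k\bigr).
\]
Both structures answer emptiness queries within the same bounds without the term $k$.
\end{theorem}

\begin{proof}
First consider capped queries. If $d$ is even, we repeat one coordinate in the points and in the query, so that in all cases the dimension is $2r+5$. We start from Lemma~\ref{lem:five} and apply Theorem~\ref{thm:step} $r$ times, taking $s=\lceil\log L\rceil$ on the word RAM. We may assume that the initial space bound per point is at least the additive term $L^{O(d^2)}$ of that theorem. Each application then multiplies the bound by $O(2^sL^{d+2})$, for a total of $2^{rs}L^{O(d^2)}$ per point. The overhead is $O(L(L/s)^r)$ on the pointer machine and $O((L/\log L)^{r+1})$ on the word RAM.

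For boxes we use the standard reduction to dominance. Consider an interval $[x,y]$ of ranks. If $x=y$, it is itself dyadic. Otherwise we bisect the smallest dyadic interval containing it, which splits $[x,y]$ into a suffix of one dyadic interval and a prefix of another. Thus a nonempty query box is a disjoint union of at most $2^d$ pieces, each the intersection of a cell with an orthant.

For each cell containing a point of $P$, and each of the $2^d$ orientations of an orthant, we build a structure for capped queries on the points in that cell. An axis is reversed, when the orientation requires it, by the map $x\mapsto n+1-x$. Each point lies in $(L+1)^d$ cells, so the total size is as stated. On the pointer machine we find the pieces and their structures by binary search, in time $O(L)$. On the word RAM this takes constant time, using most significant bits~\cite{FW93} and perfect hashing~\cite{FKS84}. We also keep one ordinary range tree for $P$.

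To answer a query, we perform the capped query of each piece whose cell contains input points, and collect the output in a list. This takes the overhead above plus $O(k)$ time. If none of these queries quits, the list is the answer. If one quits, then $k>\tau$. We discard the list and use the range tree, which takes time $O(\log^dn+k)=O(k)$.

For emptiness, we stop as soon as a capped query lists a point or quits. Either event shows that the box is nonempty.
\end{proof}

The structure can be built in expected time within a polylogarithmic factor of its size bound. Range trees tell us which corners are deep and which points a point of a cutting dominates. The lists of crossing points are passed down the pruned tree as it is built, and a cutting of $N$ points takes time $O(N\log N)$~\cite{AT18}. Each sample in Lemma~\ref{lem:sample} fails with probability $n^{-\omega(1)}$. Its guarantee is used only to bound the sizes of the sets $D$, so we can check these sizes and start again if one is too large.

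Finally, we compare with the lower bound. In \emph{rectangle stabbing}, one stores $n$ axis-parallel boxes and reports the $k$ boxes that contain a query point. Afshani, Arge, and Larsen~\cite{AAL12} proved that, if a pointer machine structure for this problem in dimension $b\ge2$ has size $nh$ and query time $Q+O(k)$, then $Q=\Omega(\log n\,(\log n/\log h)^{b-2})$.

\begin{theorem}
For each $d\ge4$ there is a constant $\gamma=O(d^2)$ such that, whenever $\log^\gamma n\le h\le n$, the optimal query time of a pointer machine structure of size $O(nh)$ is
\[
\Theta\bigl(\log n\,(\log n/\log h)^{\lfloor d/2\rfloor-2}+k\bigr),
\]
both for range reporting and for dominance reporting.
\end{theorem}

\begin{proof}
Choose $\gamma$ so that the factor $\log^{O(d^2)}n$ in Theorem~\ref{thm:main} is $O(\sqrt h)$, and set $s=\lceil(\log h)/d\rceil$. Since $r\le d/2$, we have $2^{rs}=O(\sqrt h)$, and the upper bound follows.

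The lower bound uses the reduction of~\cite{AAL10,AAL12}. Let $b=\lfloor d/2\rfloor$. A box $\prod_{i=1}^b[x_i,y_i]$ contains a point $q$ exactly when
\[
(x_1,-y_1,\dots,x_b,-y_b)\le(q_1,-q_1,\dots,q_b,-q_b).
\]
So rectangle stabbing in dimension $b$ is a special case of dominance reporting in dimension $d$, which in turn is a special case of range reporting.
\end{proof}

\section{Concluding Remarks}

We have determined the query time of orthogonal range reporting on the pointer machine with $n\log^{O(1)}n$ space, in every dimension $d\ge4$. It is $\Theta(\log n+k)$ in dimensions four and five, and the search term grows by a factor of $\log n/\log\log n$ at each even dimension from six on. On the word RAM we have roughly halved the exponent of the search time.

We have not tried to minimize the number of logarithmic factors in the space bound, and the structure as described is too large for practical use. Chazelle~\cite{Cha90} showed that polylogarithmic search time on the pointer machine requires space $\Omega(n(\log n/\log\log n)^{d-1})$. We do not know whether this space and the optimal query time can be achieved together. A splitting rule for which the exponent in Lemma~\ref{lem:line} does not depend on the dimension would be a step in that direction.

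It also remains open whether our word RAM bound is optimal for $d\ge6$, and whether similar query times are possible with polylogarithmic time per insertion or deletion.

\end{document}
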